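\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

\title[Nonlocal equations with continuous kernels]{Sharp uniqueness results for nonlocal equations with continuous kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much continuity in $x$ is needed for uniqueness for linear nonlocal operators with kernels $b(x,y)|y|^{-n-\sigma(x)}$. The comparison principle holds, and the martingale problem is well posed, if $b$ and $\sigma$ have moduli of continuity $\kappa|\log r|^{-1/2}$ and $\kappa|\log r|^{-1}$, with $\kappa$ small. For large $\kappa$, both conclusions fail in every dimension. They fail for constant order with $b$ arbitrarily close to $1$, and also for $-(-\Delta)^{\sigma(x)/2}$. In particular, the Stroock--Varadhan theorem extends to neither class of operators.
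\end{abstract}

\maketitle

\section{Introduction}

The linear integro-differential equation
\begin{equation}\label{EQ}
Lu(x):=\int_{\R^n}\big(u(x+y)+u(x-y)-2u(x)\big)\K(x,y)\,dy=f(x),\quad x\in\Omega,
\end{equation}
governs expected costs for a particle that moves by jumps, at rates prescribed by $\K$. We consider kernels
\begin{equation}\label{KER}
\K(x,y)=\frac{b(x,y)}{|y|^{n+\sigma(x)}},\qquad \Lambda^{-1}\le b\le\Lambda,\qquad 0<\sigma_0\le\sigma(x)\le\sigma_1<2,
\end{equation}
which are only measurable in $y$. A basic question is whether the rates determine the motion, that is, whether the martingale problem for $L$ is well posed. Its analytic counterpart is the uniqueness of viscosity solutions of \eqref{EQ}.

For nondegenerate diffusions, continuity of the coefficients is enough, by the theorem of Stroock and Varadhan \cite{SV}. We show that this is false for \eqref{EQ}, and we find the amount of continuity that is required. Let $\omega_\sigma$ be the modulus of continuity of $\sigma$, and let $\omega_b$ be that of $b(\cdot,y)$, uniformly in $y$. Our first result, Theorem \ref{UNIQ}, gives uniqueness in both senses when
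\begin{equation}\label{MOD}
\omega_b(r)\le\frac{\kappa}{\sqrt{\log_2(1/r)}},\qquad
\omega_\sigma(r)\le\frac{\kappa}{\log_2(1/r)}\qquad\text{for all small }r,
\end{equation}
and $\kappa$ is small. The second, Theorem \ref{NONUNIQ}, shows that each bound is optimal up to the value of $\kappa$. For large $\kappa$, uniqueness fails for an operator of any prescribed constant order with $b$ as close to $1$ as we wish. It also fails for a fractional Laplacian of variable order.

In the local case, the counterexamples of Nadirashvili \cite{Na} and Safonov \cite{Sa} need discontinuous coefficients and $n\ge3$. Stroock \cite{St} allowed jumps in the presence of a nondegenerate diffusion. For pure jump operators of constant order, continuity in $x$ suffices if the kernel is homogeneous and smooth in $y$; see \cite{Ko,MP1}. General kernels were treated under H\"older continuity in \cite{MP2}. Bass and Tang \cite{BT} used a condition of a different kind, which forces the oscillation of $b(\cdot,y)$ to decay as $y\to0$. For variable order, the fundamental result is that of Bass \cite{Ba}, who proved well-posedness for $-(-\Delta)^{\sigma(x)/2}$ on the line when $\sigma$ is Dini continuous. The work closest to Theorem \ref{UNIQ} is that of Jin \cite{Ji}, who treats the class \eqref{KER} under Dini type conditions on both $b$ and $\sigma$. To the best of our knowledge, it was not known whether continuity alone suffices in either of the two cases of Theorem \ref{NONUNIQ}. Neither modulus in \eqref{MOD} is Dini, whereas \eqref{MOD} holds for every $\kappa>0$ as soon as $\omega_b^2$ and $\omega_\sigma$ are Dini. We refer to \cite{Ry} for recent Sobolev estimates with irregular kernels, and to \cite{JX} for the failure of the integral ABP estimate, one of the main tools of the local theory.

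A related setting is the Cordes--Nirenberg theory of dos Prazeres, Sobral and Urbano \cite{PSU}, which builds on \cite{CS1,CS2}. Their kernels deform under rescaling. They therefore let the ellipticity class move with the scale, and compare each rescaled operator with a frozen one, uniformly along the family. Our kernels also change with the scale. At scale $2^{-k}$, the kernel \eqref{KER} becomes a multiple of
$$
b(x,2^{-k}y)\,|y|^{-n-\sigma(x)},
$$
whose shape depends on $k$ and whose ellipticity class depends on $x$. We freeze it separately at every scale. In an estimate of order lower than $\sigma$, the resulting errors are damped from one scale to the next. Uniqueness is decided at order exactly $\sigma$, where they accumulate.

The new point is the way in which they accumulate. Over the scales $M\le k\le2M$, the errors due to $b$ add up like orthogonal vectors, to a total of $\sqrt M\,\omega_b(2^{-M})$. Those due to $\sigma$ come, to leading order, from powers of a single function, and their total is $M\omega_\sigma(2^{-M})$. If both totals are small, we obtain a contraction for the adjoint equation. If one of them is large, the kernel can be deformed so that a sign chosen at an arbitrarily small scale is passed on to all larger scales.

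Several ingredients have precedents elsewhere. Square summability over scales appears in the work of Coifman and Meyer \cite{CM} on pseudodifferential operators, and in the uniqueness theory of $g$-measures \cite{JO,BHS}. The majority rule in our first example is inspired by Bramson and Kalikow \cite{BK}, and the use of infinitely many homogenization steps goes back to \cite{Na,Sa}. We do not determine the critical value of $\kappa$, and our constants are not claimed to be uniform as $\sigma_1\to2$.

Section \ref{S2} contains the definitions and a lemma on measures. In Section \ref{S3} we prove a stability lemma and the approximation estimate for the adjoint equation. Uniqueness is established in Section \ref{S4}, and the counterexamples are built in Section \ref{S5}.

\section{Preliminaries, definitions and the main assumption}\label{S2}

All operators below satisfy \eqref{KER}, with $b$ Borel measurable and $\omega_b(r),\omega_\sigma(r)\to0$ as $r\to0$. A constant is \emph{universal} if it depends only on $n,\Lambda,\sigma_0,\sigma_1$. Unless otherwise stated, $c$ and $C$ are universal, while $C'$ may also depend on $L$. We write
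$$
D_yu(x)=u(x+y)-u(x),\qquad \delta_y=D_y+D_{-y}.
$$
The operator $L$ maps $C_b^2=C_b^2(\R^n)$ boundedly into $C_b$, and
\begin{equation}\label{PROD}
L(uv)-uLv=\int_{\R^n}\big(v\,\delta_yu+D_yu\,D_yv+D_{-y}u\,D_{-y}v\big)\K(\cdot,y)\,dy.
\end{equation}
Hence, if $\tau\in(0,1)$ and $1+\tau>\sigma_1$,
\begin{equation}\label{COMM}
|L(uv)-uLv|\le C_\tau\|u\|_{C^2}\|v\|_{C^\tau}.
\end{equation}

\begin{definition}[Viscosity solution]
Let $u\in C_b$ and $f\in C(\Omega)$. We write $Lu\ge f$ in $\Omega$ if $L\varphi(x)\ge f(x)$ whenever $\varphi\in C_b^2$ and $u-\varphi$ has a global maximum at $x\in\Omega$. We write $Lu\le f$ if $L(-u)\ge-f$. A solution satisfies both inequalities.
\end{definition}

This is equivalent to the definition with local test functions used in \cite{CS1,PSU}; see \cite{BI}.

\begin{definition}[Martingale problem]
A probability $\PP$ on c\`adl\`ag paths in $\R^n$ solves the martingale problem for $L$ if $\varphi(X_t)-\int_0^tL\varphi(X_{t'})\,dt'$ is a martingale for all $\varphi\in C_c^\infty$, and hence for all $\varphi\in C_b^2$. The problem is well posed if there is exactly one solution for each initial law.
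\end{definition}

We use three classical facts. Solutions exist for every initial law \cite{St}, \cite[Section 4.5]{EK}. Under any solution, the jumps of $X$ have compensator
\begin{equation}\label{LEVY}
\big(\K(X_t,y)+\K(X_t,-y)\big)\,dy\,dt;
\end{equation}
see \cite[Theorem II.2.42]{JS}. Finally, the problem is well posed if solutions starting from the same point always have the same one-dimensional distributions. This follows from \cite[Theorem 4.4.2]{EK} by conditioning on $X_0$.

\begin{definition}[Adjoint equation]
Let $\lambda>0$ and $g\in L^1\cap L^2$. A finite signed measure $\mu$ solves $(\lambda-L)^*\mu=g$ if
\begin{equation}\label{ADJ}
\int(\lambda\varphi-L\varphi)\,d\mu=\int\varphi g\,dx\qquad\text{for all }\varphi\in C_b^2.
\end{equation}
\end{definition}

Our main assumption is \eqref{MOD}, which we restate as follows.

\medskip
\noindent{\bf [A$_\kappa$]} For all large $t$, we have $\omega_b(2^{-t})\le\kappa\,t^{-1/2}$ and $\omega_\sigma(2^{-t})\le\kappa\,t^{-1}$.
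\medskip

We next fix some tools. Let $\rho$ and $\phi$ be real radial Schwartz functions such that $\rho\ge0$, $\int\rho=1$, $\widehat\rho$ is supported in $B_1$, and $\mathbf 1_{B_1}\le\widehat\phi\le\mathbf 1_{B_2}$. We write $\rho_t=2^{tn}\rho(2^t\cdot)$, and similarly for other convolution kernels. Let $\Delta_k$ be convolution with $\phi_k-\phi_{k-1}$. Its multiplier vanishes unless $2^{k-1}<|\xi|<2^{k+1}$. Let $\mathcal B_t\subset C_b^2$ be the space of real $L^2$ functions with spectrum in $\{|\xi|\le2^t\}$.

For $M\ge1$ and a bounded function $h$ with modulus of continuity $\omega_h$, put
$$
[h]_M=\sup_{t\ge M}\,(t/M)^{1/2}\omega_h(2^{-t}),\qquad \|h\|_M=\|h\|_\infty+[h]_M.
$$
This norm is translation invariant and submultiplicative. Moreover,
\begin{equation}\label{NORM}
\begin{gathered}
{}[h]_M\le2^{-M}\operatorname{Lip}h,\qquad [e^h]_M\le\|e^h\|_\infty[h]_M,\\
\|h-\rho_t*h\|_\infty\le C\omega_h(2^{-t}).
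\end{gathered}
\end{equation}
The last bound follows from $\omega_h(Rr)\le(1+R)\omega_h(r)$. With a finite signed measure $\mu$ we associate the finite quantities
\begin{align*}
m(t)&=\sup\Big\{\Big|\int v\,d\mu\Big|:\ v\in\mathcal B_t,\ \|v\|_{L^2}\le1\Big\},\\
\mm(M)&=\sup\Big\{\Big|\int hv\,d\mu\Big|:\ v\in\mathcal B_{2M+2},\ \|v\|_{L^2}\le1,\ \|h\|_M\le1\Big\}.
\end{align*}
By Plancherel's theorem, $m(t)^2=(2\pi)^{-n}\int_{|\xi|\le2^t}|\widehat\mu|^2\,d\xi$.

\begin{lemma}\label{PAIR}
We have $\mm(M)\le CM^{1/4}\sup_{t\ge M}t^{-1/4}m(t)$. If $\mu\ge0$, then also $\mm(M)\le Cm(2M)$.
\end{lemma}

\begin{proof}
Take $h$ and $v$ as in the definition of $\mm(M)$. Write $h=\sum_{i\ge0}h_i$, where $h_0=\rho_M*h$ and $h_i=(\rho_{2^iM}-\rho_{2^{i-1}M})*h$ for $i\ge1$. By \eqref{NORM}, $\|h_i\|_\infty\le C2^{-i/2}$. Since $h_iv\in\mathcal B_{2^{i+3}M}$,
$$
\Big|\int hv\,d\mu\Big|\le C\sum_{i\ge0}2^{-i/2}m(2^{i+3}M),
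$$
which gives the first bound.

For the second, let $\Phi=\rho*(1+|\cdot|)^{-n-1}$. This function is integrable, has spectrum in $B_1$, and satisfies $|\phi_2|\le C\Phi$. As $v=\phi_{2M+2}*v$, we get $|hv|\le C\Phi_{2M}*|v|$. The right-hand side belongs to $\mathcal B_{2M}$ and has $L^2$ norm at most $C$. It remains to integrate against $\mu\ge0$.
\end{proof}

\section{Approximation results}\label{S3}

We begin with a stability lemma. Its proof is standard, although the order, and with it the ellipticity class, may change along the sequence.

\begin{lemma}\label{STAB}
Let the coefficients of $L^J$ satisfy \eqref{KER} with fixed constants and converge uniformly to those of $L$.
\begin{itemize}
\item[(i)] If $L^Ju^J\ge f$ in an open set $\Omega$ and $u^J\to u$ uniformly in $\R^n$, then $Lu\ge f$ in $\Omega$.
\item[(ii)] If $\PP^J$ solves the martingale problem for $L^J$ starting from $x$, then a subsequence converges weakly to a solution for $L$ starting from $x$.
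\end{itemize}
\end{lemma}

\begin{proof}
By dominated convergence, $L^J\varphi\to L\varphi$ uniformly for every $\varphi\in C_b^2$.

For (i), let $u-\varphi$ have a global maximum at $x_0\in\Omega$, and put $\varphi^\eps=\varphi+\eps(1-e^{-|x-x_0|^2})$. For large $J$, the function $u^J-\varphi^\eps$ has a global maximum at a point $x_J$, and $x_J\to x_0$. Thus $L^J\varphi^\eps(x_J)\ge f(x_J)$. Let $J\to\infty$ and then $\eps\to0$.

For (ii), the $L^J$ are uniformly bounded on $C_b^2$, and $|L^J(\varphi(\cdot/R))|\le C_\varphi R^{-\sigma_0}$ for $R\ge1$. The second bound gives compact containment, and tightness follows from \cite[Theorems 3.9.1 and 3.9.4]{EK}. Since $L\varphi\in C_b$, the martingale property passes to the limit \cite[Lemma 4.5.1]{EK}.
\end{proof}

The next lemma is the central estimate of the paper. It compares $L$, at each scale of a long block, with a frozen operator adapted to that scale.

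\begin{lemma}\label{BLOCK}
Assume {\rm[A$_\kappa$]} with $0<\kappa\le1$. There is an integer $M_0$, depending on $L$ and $\kappa$ but not on $\lambda$, such that every solution of \eqref{ADJ} satisfies
$$
m(2M)^2\le m(M)^2+C\kappa^2\mm(M)^2+C\|g\|_{L^2}^2
$$
for all integers $M\ge M_0$.
\end{lemma}

\begin{proof}
Throughout, $M$ is large and $M\le k\le2M$. We write $\mm=\mm(M)$, $\eps=2^{-M/2}$ and
$$
\mu_k=\Delta_k\mu,\qquad v_k=\Delta_k\mu_k,\qquad e_k=\|\mu_k\|_{L^2},\qquad E^2=\sum_ke_k^2.
$$
The multipliers of these $\Delta_k$ add up to $1$ on $\{2^M\le|\xi|\le2^{2M}\}$, and at most two are nonzero at any point. Hence $m(2M)^2-m(M)^2\le2E^2$, and it suffices to prove
\begin{equation}\label{GOAL}
E\le C\kappa\,\mm+C\|g\|_{L^2}.
\end{equation}

\emph{Step 1: the frozen operators.} Put $r=2^k|y|$ and
$$
W(r)=(1+|\log r|)\max\{r^{-\sigma_0},r^{-\sigma_1}\}.
$$
Note that $2^{M/2}|y|\le\eps r$. For $v=\mu_k$ or $v=v_k$, we have
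\begin{equation}\label{BERN}
\|D_yv\|_{L^2}\le C\min\{1,r\}e_k,\qquad \|\delta_yv\|_{L^2}\le C\min\{1,r\}^2e_k.
\end{equation}
For $0<a\le1$, the inequality $\min\{1,ar\}\le a^{\sigma_0/2}\min\{r,r^{\sigma_0/2}\}$ gives
\begin{equation}\label{INT}
\int_{\R^n}\min\{1,ar\}\min\{1,r\}W(r)\frac{dy}{|y|^n}\le Ca^{\sigma_0/2}.
\end{equation}

Let $\tilde\sigma=\rho_{M/4}*\sigma$, which takes values in $[\sigma_0,\sigma_1]$, and let $\beta=\sigma-\tilde\sigma$. By [A$_\kappa$] and \eqref{NORM},
\begin{equation}\label{BETA}
\|M\beta\|_M\le C\kappa,\qquad\text{and so}\qquad \|2^{k\beta}\|_M\le C.
\end{equation}
Define
$$
a_k=\frac1{\lambda+2^{k\tilde\sigma}},\qquad \theta_k=2^{k\tilde\sigma}a_k=1-\lambda a_k,\qquad P_k(x,y)=\theta_k(x)b(x,y)r^{-\sigma(x)}.
$$
Then $a_k\K=2^{k\beta}P_k|y|^{-n}$. Let $\tilde\theta_k$ and $\tilde P_k$ be the convolutions in $x$ of $\theta_k$ and $P_k$ with $\rho_{M/2}$.

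We have $\theta_k=\Theta(k\tilde\sigma\log2-\log\lambda)$, where $\Theta(z)=(1+e^{-z})^{-1}$ has bounded derivatives of every order. So $\operatorname{Lip}\theta_k\le CM2^{M/4}$, uniformly in $\lambda$. For $t\ge M/2$, it follows that $\omega_{\theta_k}(2^{-t})\le\kappa t^{-1/2}$ and $\omega_{P_k(\cdot,y)}(2^{-t})\le C\kappa t^{-1/2}W(r)$. Therefore
\begin{equation}\label{FREEZE}
\|\theta_k-\tilde\theta_k\|_M\le\frac{C\kappa}{\sqrt M},\qquad
\|(P_k-\tilde P_k)(\cdot,y)\|_M\le\frac{C\kappa}{\sqrt M}\,W(r).
\end{equation}
The frozen operators are
$$
T_kv=\int_{\R^n}\delta_yv\;\tilde P_k(\cdot,y)\frac{dy}{|y|^n},\qquad \mathcal A_kv=(1-\tilde\theta_k)v-T_kv.
$$
We will test \eqref{ADJ} with $a_kv_k$, using the identity
\begin{equation}\label{SPLIT}
(\lambda-L)(a_kv_k)=\mathcal A_kv_k-(2^{k\beta}-1)T_kv_k-Q_k-R_k,
\end{equation}
where $R_k=L(a_kv_k)-a_kLv_k$ and
$$
Q_k=(\theta_k-\tilde\theta_k)v_k+2^{k\beta}\int_{\R^n}\delta_yv_k\,(P_k-\tilde P_k)(\cdot,y)\frac{dy}{|y|^n}.
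$$

\emph{Step 2: coercivity.} We claim that
\begin{equation}\label{GARD}
\int\mathcal A_kv_k\,d\mu\ge ce_k^2-C\eps e_k\mm.
\end{equation}
The commutator of $\Delta_k$ with multiplication by $h$ has norm at most $C2^{-k}\operatorname{Lip}h$ on $L^2$. Also, $\operatorname{Lip}\tilde\theta_k\le C2^{M/2}$ and $\operatorname{Lip}\tilde P_k(\cdot,y)\le C2^{M/2}W(r)$. By \eqref{BERN} and \eqref{INT}, the function $\mathcal A_kv_k-\Delta_k\mathcal A_k\mu_k\in\mathcal B_{2M+2}$ has $L^2$ norm at most $C\eps e_k$. So it is enough to show that $\int\mu_k\mathcal A_k\mu_k\,dx\ge ce_k^2$.

We use the identity
$$
-2\mu_k\delta_y\mu_k=|D_y\mu_k|^2+|D_{-y}\mu_k|^2-\delta_y(\mu_k^2).
$$
In the last term we move $\delta_y$ onto $\tilde P_k(\cdot,y)$. Since $|\delta_y\tilde P_k(\cdot,y)|\le C\min\{1,\eps r\}^2W(r)$, its contribution is at most $C\eps^{\sigma_0/2}e_k^2$ in absolute value. For $|y|\le2^{-k}$ we have $\tilde P_k\ge\tilde\theta_k/\Lambda$ and
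$$
\int(1-\tilde\theta_k)|D_y\mu_k|^2dx\le4\int(1-\tilde\theta_k)\mu_k^2\,dx+C\eps e_k^2.
$$
As $\tilde P_k\ge0$ and $0\le\tilde\theta_k\le1$, we obtain
$$
\int\mu_k\mathcal A_k\mu_k\,dx\ge c\,2^{kn}\int_{|y|\le2^{-k}}\|D_y\mu_k\|_{L^2}^2\,dy-C\eps^{\sigma_0/2}e_k^2\ge ce_k^2.
$$
The last inequality follows from Plancherel's theorem, because $|\xi|\ge2^{k-1}$ on the spectrum of $\mu_k$.

\emph{Step 3: the two critical errors.} By \eqref{BERN}--\eqref{FREEZE} and the definition of $\mm$, applied for each fixed $y$,
\begin{equation}\label{ERRB}
\sum_k\Big|\int Q_k\,d\mu\Big|\le\frac{C\kappa}{\sqrt M}\,\mm\sum_ke_k\le C\kappa\,\mm E.
\end{equation}
Next, $\|T_kv_k\|_{L^2}\le Ce_k$, and the spectrum of $T_kv_k$ lies in $\{2^{k-2}\le|\xi|\le2^{k+2}\}$. These annuli have bounded overlap. Hence, for every $l\ge1$, the function
$$
F_l=\sum_k\Big(\frac{k}{2M}\Big)^lT_kv_k\in\mathcal B_{2M+2}
$$
satisfies $\|F_l\|_{L^2}\le CE$. Expanding the exponential and using \eqref{BETA}, we find
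\begin{equation}\label{ERRS}
\Big|\sum_k\int(2^{k\beta}-1)T_kv_k\,d\mu\Big|
=\Big|\sum_{l\ge1}\frac1{l!}\int(2M\beta\log2)^lF_l\,d\mu\Big|\le C\kappa\,\mm E.
\end{equation}

\emph{Step 4: the commutator.} We first show that, for $|z|\le|y|$,
\begin{equation}\label{WEIGHT}
\big\|\K(\cdot,y)\,2^{-k\tilde\sigma(\cdot+z)}\big\|_M\le C'W(r)|y|^{-n}.
\end{equation}
Write $|y|=2^{-j}$ with $j\in\R$, and let $j'$ be the point of $[0,k]$ closest to $j$. The function in \eqref{WEIGHT} equals $b\,2^Y|y|^{-n}$, where
\begin{align*}
Y(x)&=j\sigma(x)-k\tilde\sigma(x+z)\\
&=(j-j')\sigma(x)+(j'-k)\tilde\sigma(x+z)+j'\big(\sigma(x)-\tilde\sigma(x+z)\big).
\end{align*}
The last term is at most $\sup_{t\ge0}t\,\omega_\sigma(2^{-t})+2M\|\beta\|_\infty\le C'$. The first two add up to at most $(j-k)\sigma_0$ if $j\le k$, and to at most $(j-k)\sigma_1$ if $j\ge k$. Thus $2^Y\le C'\max\{r^{-\sigma_0},r^{-\sigma_1}\}$. Moreover,
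$$
[Y]_M\le(|j|+k)/M\le C(1+|\log r|),\qquad \|b(\cdot,y)\|_M\le C.
$$
Now \eqref{WEIGHT} follows from \eqref{NORM}.

For $1\le i\le3$ we have $|\nabla^i(k\tilde\sigma)|\le C2^{iM/2}$. Hence, for $i=0,1,2$, we can write $\nabla^ia_k=2^{-k\tilde\sigma}A_i$, with $|A_i|\le C2^{iM/2}$ and $\operatorname{Lip}A_i\le C2^{(i+1)M/2}$, uniformly in $\lambda$. In particular, $\|A_i\|_M\le C2^{iM/2}$. Taylor's formula with integral remainder and \eqref{WEIGHT} give
\begin{align*}
\|\K(\cdot,y)D_{\pm y}a_k\|_M&\le C'\min\{1,\eps r\}W(r)|y|^{-n},\\
\|\K(\cdot,y)\delta_ya_k\|_M&\le C'\min\{1,\eps r\}^2W(r)|y|^{-n}.
\end{align*}
By \eqref{PROD}, \eqref{BERN} and \eqref{INT},
\begin{equation}\label{ERRC}
\Big|\int R_k\,d\mu\Big|\le C'\eps^{\sigma_0/2}e_k\mm.
\end{equation}

\emph{Step 5: conclusion.} Take $M_0$ so large that the factors $C\eps$ in \eqref{GARD} and $C'\eps^{\sigma_0/2}$ in \eqref{ERRC} are at most $\kappa/\sqrt M$. We integrate \eqref{SPLIT} against $\mu$ and sum over $k$. Since $|\int a_kv_kg\,dx|\le2^{-k\sigma_0}e_k\|g\|_{L^2}$, the estimates \eqref{GARD}, \eqref{ERRB}, \eqref{ERRS} and \eqref{ERRC} yield
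$$
cE^2\le C\kappa\,\mm E+CE\|g\|_{L^2}.
$$
This is \eqref{GOAL}.
\end{proof}

\begin{proposition}\label{GREEN}
There is a universal $\kappa_0>0$ with the following property. If {\rm[A$_{\kappa_0}$]} holds, there is $\lambda_0$ such that, for $\lambda\ge\lambda_0$ and $g\in L^1\cap L^2$, equation \eqref{ADJ} has at most one nonnegative solution.
\end{proposition}

\begin{proof}
For a nonnegative solution, Lemmas \ref{PAIR} and \ref{BLOCK} give
$$
(1-C\kappa_0^2)\,m(2M)^2\le m(M)^2+C\|g\|_{L^2}^2.
$$
We require $1-C\kappa_0^2\ge2^{-1/4}$. Iterating along $M=2^iM_0$, we get $m(t)=O(t^{1/8})$ as $t\to\infty$.

Now let $\mu$ be the difference of two nonnegative solutions, and let $m$ and $\mm$ refer to $\mu$. By the above,
$$
D:=\sup_{t\ge M_0}t^{-1/4}m(t)<\infty.
$$
Lemma \ref{PAIR} gives $\mm(M)\le CDM^{1/4}$ for $M\ge M_0$. We apply Lemma \ref{BLOCK} with $g=0$ and sum a geometric series:
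$$
m(2^iM_0)^2\le m(M_0)^2+C\kappa_0^2D^2(2^iM_0)^{1/2}.
$$
Since $m$ is nondecreasing, $D\le m(M_0)+C\kappa_0D$. Decreasing $\kappa_0$, we obtain $D\le2m(M_0)$.

Finally, $\|\K(\cdot,y)\|_{M_0}\le CW(|y|)|y|^{-n}$. So, for $v\in\mathcal B_{M_0}$,
$$
\lambda\Big|\int v\,d\mu\Big|=\Big|\int Lv\,d\mu\Big|\le C'\mm(M_0)\|v\|_{L^2}\le C'D\|v\|_{L^2},
$$
with $C'$ independent of $\lambda$. Thus $D\le2C'D/\lambda$. For large $\lambda$ this forces $D=0$, that is, $\mu=0$.
\end{proof}

\section{Uniqueness for variable coefficients}\label{S4}

We can now state the first main result.

\begin{theorem}\label{UNIQ}
There is $\kappa_0=\kappa_0(n,\Lambda,\sigma_0,\sigma_1)>0$ such that the following holds for every operator satisfying \eqref{KER} and {\rm[A$_{\kappa_0}$]}.
\begin{itemize}
\item[(i)] Let $\Omega$ be open and bounded, let $f\in C_b(\Omega)$, and let $u,v$ be bounded and uniformly continuous in $\R^n$. If $Lu\ge f$ and $Lv\le f$ in $\Omega$, and $u\le v$ outside $\Omega$, then $u\le v$ in $\R^n$.
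\item[(ii)] The martingale problem for $L$ is well posed.
\end{itemize}
\end{theorem}

We take $\kappa_0$ and $\lambda_0$ from Proposition \ref{GREEN}. The passage from measures to viscosity solutions is a duality argument, of a type familiar in optimal control \cite{FV}.

\begin{lemma}\label{DUAL}
Let $\lambda\ge\lambda_0$ and let $g\in L^2$ be a probability density. Then \eqref{ADJ} has exactly one nonnegative solution $\mu_g$, and its mass is $1/\lambda$. If $u,h\in C_b$ and $Lu\ge h$ in $\R^n$, then
$$
\int ug\,dx\le\int(\lambda u-h)\,d\mu_g.
$$
\end{lemma}

\begin{proof}
We first note that, for such $u$ and $h$,
\begin{equation}\label{CLASSICAL}
\varphi\in C_b^2,\quad\lambda\varphi-L\varphi\ge\lambda u-h\qquad\Longrightarrow\qquad u\le\varphi.
\end{equation}
Indeed, let $S=\sup(u-\varphi)$ and pick $x_1$ with $(u-\varphi)(x_1)>S-\eps$. Fix $\zeta\in C_c^\infty$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$. Then $u-\varphi+\eps\zeta(\cdot-x_1)$ attains its maximum at a point $x$ where $u-\varphi>S-\eps$. There $L\varphi\ge h-C\eps$, so $\lambda(S-\eps)\le C\eps$. Hence $S\le0$.

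For $F\in C_b$, define
$$
p(F)=\inf\Big\{\int\varphi g\,dx:\ \varphi\in C_b^2,\ \lambda\varphi-L\varphi\ge F\Big\}.
$$
This functional is sublinear. Using constant functions, as competitors and in \eqref{CLASSICAL}, we see that $\inf F\le\lambda p(F)\le\sup F$.

Fix $F$. By the Hahn--Banach theorem, there is a linear functional $\ell\le p$ on $C_b$ with $\ell(F)=p(F)$. It is positive. Taking $\pm\varphi$ as competitors gives $\ell(\lambda\varphi-L\varphi)=\int\varphi g\,dx$ for all $\varphi\in C_b^2$. With $\varphi=1-\zeta(\cdot/R)$, this shows that $\ell(1-\zeta(\cdot/R))\to0$ as $R\to\infty$. Therefore $\ell$ is integration against a nonnegative measure of mass $1/\lambda$, which solves \eqref{ADJ}.

By Proposition \ref{GREEN}, this measure $\mu_g$ does not depend on $F$. So $p(F)=\int F\,d\mu_g$ for all $F\in C_b$. We conclude by taking $F=\lambda u-h$ and using \eqref{CLASSICAL}.
\end{proof}

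\begin{proof}[Proof of Theorem \ref{UNIQ}(i)]
Suppose that $\sup(u-v)>0$. After multiplying $u,v,f$ by a constant, we may assume that the supremum is $16$. It is attained at some $x_0\in\Omega$. Choose $\varphi\in C_b^2$ with $|\varphi-(u+v)/2|\le1$, and set
$$
A=u-4-\varphi,\qquad B=\varphi-v-4.
$$
Both functions differ from $(u-v)/2-4$ by at most $1$. So they are at most $5$ everywhere, positive at $x_0$, and at most $-3$ outside $\Omega$. Also, $A+B\le8$. Hence
$$
U=\max\{u-4,\varphi\}\qquad\text{and}\qquad V=\min\{v+4,\varphi\}
$$
satisfy $U-V=A^++B^+\le8$, with equality at $x_0$.

Take a nonzero $\zeta\in C_c^\infty(\R^n\setminus\overline\Omega)$ with $0\le\zeta\le3$. Then $L\zeta\ge c_0$ in $\Omega$, for some $c_0>0$. We have $U\ge u-4+\zeta$, with equality on the open set $\{A>0\}\subset\Omega$. So $LU\ge f+c_0$ in that set. At every other point, a test function for $U$ also touches $\varphi$ from above. It follows that $LU\ge h_1$ in $\R^n$, for some $h_1\in C_b$ with $h_1(x_0)=f(x_0)+c_0$. Similarly, $LV\le h_2$ in $\R^n$, for some $h_2\in C_b$ with $h_2(x_0)=f(x_0)$.

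Pick $\psi\in C_b^2$ with $\psi\le h_1-h_2$ and $\psi(x_0)=c_0/2$. Applying Lemma \ref{DUAL} to $U$ and $-V$, and then \eqref{ADJ} to $\psi$, we get
$$
\int(U-V)g\,dx\le8-\int\psi\,d\mu_g\le8-\frac1\lambda\int\psi g\,dx+\frac{\|L\psi\|_\infty}{\lambda^2}.
$$
Letting $g$ concentrate at $x_0$ gives $\lambda c_0/2\le\|L\psi\|_\infty$. This is false for large $\lambda$.
\end{proof}

For (ii), we must pass from initial densities to initial points. We use that a single jump spreads the law over an annulus, in the spirit of Bass and Levin \cite{BL}.

\begin{proof}[Proof of Theorem \ref{UNIQ}(ii)]
Fix $f\in C_b$ and $\lambda\ge\lambda_0$. For a solution $\PP$, put
$$
I(\PP)=\E\int_0^\infty e^{-\lambda t}f(X_t)\,dt.
$$
If $X_0$ has a density $g\in L^2$, the discounted occupation measure solves \eqref{ADJ}, so $I(\PP)=\int f\,d\mu_g$. By uniqueness, this is a bounded affine function of the probability density $g$. Hence there is $v\in L^\infty$ such that
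\begin{equation}\label{REP}
I(\PP)=\int vg\,dx\qquad\text{whenever $X_0$ has a density }g\in L^2.
\end{equation}

Fix $x_0$. Let $\overline v$ and $\underline v$ be the limits, as $\eps\to0$, of the essential supremum and infimum of $v$ over $B_\eps(x_0)$. Consider any solution $\PP$ with $X_0\in B_\eps(x_0)$ almost surely. In what follows, constants may depend on $L$ but not on $\eps$ or $\PP$, and $o(1)$ is uniform in $\PP$ as $\eps\to0$.

Let $T$ be the time of the first jump longer than $\eps$. By \eqref{LEVY}, such jumps occur at a rate of at least $c\eps^{-\sigma_0}$, so $\E T\le C\eps^{\sigma_0}$. Again by \eqref{LEVY}, $X_T$ has the bounded density
$$
g_\PP(z)=\E\int_0^T\big(\K(X_t,z-X_t)+\K(X_t,X_t-z)\big)\mathbf 1_{\{|z-X_t|>\eps\}}\,dt.
$$
By optional stopping, $X_{T+\cdot}$ solves the martingale problem. Shifting time by $T$ changes $I$ by at most $2\|f\|_\infty\E T$. Thus \eqref{REP} gives
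$$
I(\PP)=\int vg_\PP\,dx+o(1).
$$
Moreover, $g_\PP$ concentrates at $x_0$, uniformly in $\PP$, because $|\E\varphi(X_T)-\E\varphi(X_0)|\le\|L\varphi\|_\infty\E T$ for $\varphi\in C_b^2$.

Let $T'$ be the minimum of $T$ and the exit time from $B_{2\eps}(x_0)$. By [A$_{\kappa_0}$], $\eps^{\sigma(x)}$ is comparable to $\eps^{\sigma(x_0)}$ in that ball. Using a cutoff that vanishes in $B_\eps(x_0)$ and equals $1$ outside $B_{2\eps}(x_0)$, together with \eqref{LEVY}, we find
$$
1\le\PP\big(X_{T'}\notin B_{2\eps}(x_0)\big)+\PP(T'=T)\le C\eps^{-\sigma(x_0)}\E T'.
$$
Consequently, $g_\PP\ge c\eps^{-n}$ on $B_{4\eps}(x_0)\setminus B_{3\eps}(x_0)$. Let $v_\eps$ be the mean of $v$ over this annulus. For a fixed $c_1\in(0,1)$, we obtain
\begin{equation}\label{OSC}
(1-c_1)\underline v-o(1)\le I(\PP)-c_1v_\eps\le(1-c_1)\overline v+o(1).
\end{equation}

We apply \eqref{OSC} and \eqref{REP} to all bounded initial densities supported in $B_\eps(x_0)$, and let $\eps\to0$. This gives $\overline v-\underline v\le(1-c_1)(\overline v-\underline v)$, so $\overline v=\underline v$. Then \eqref{OSC} shows that $I(\PP)=\overline v$ for every solution starting from $x_0$. Since $f$ and $\lambda\ge\lambda_0$ are arbitrary, uniqueness of Laplace transforms and right continuity determine the law of each $X_t$. Well-posedness follows.
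\end{proof}

\section{Nonuniqueness for continuous coefficients}\label{S5}

The second main result shows that neither bound in [A$_\kappa$] can be relaxed.

\begin{theorem}\label{NONUNIQ}
Let $n\ge1$ and $s\in(0,2)$. There is $\kappa_1=\kappa_1(n,s)$ such that, for every $\eta>0$, each of the classes
\begin{itemize}
\item[(a)] $\sigma\equiv s$, $b$ is even in $y$, and $|b-1|\le\eta$;
\item[(b)] $L=-(-\Delta)^{\sigma(x)/2}$, with $|\sigma-s|\le\eta$,
\end{itemize}
contains an operator that satisfies {\rm[A$_{\kappa_1}$]} and has the following properties. The comparison principle of Theorem \ref{UNIQ}{\rm(i)} fails in $B_1$, and the martingale problem has at least two solutions from every starting point. In case {\rm(a)}, there is also a smooth $f$ for which
\begin{equation}\label{DIR}
Lu=f\quad\text{in }B_1,\qquad u=0\quad\text{in }\R^n\setminus B_1,
\end{equation}
has two distinct viscosity solutions.
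\end{theorem}

In case (b), $b$ is the usual normalizing constant, which is a smooth positive function of $\sigma(x)$. In case (a), if $s>1$ and $\eta$ is small, both solutions are locally $C^{1,\alpha}$ by \cite{PSU}. So the Cordes--Nirenberg condition gives regularity but not uniqueness.

Put $\tau=s/2$. We may assume that $\eta$ is small. Then all operators in (a) and (b) satisfy \eqref{KER} with constants depending only on $n$ and $s$, and \eqref{COMM} applies. The theorem will follow from the next statement.

\begin{proposition}\label{BARRIER}
Each of the classes {\rm(a)} and {\rm(b)} contains an operator $L$ satisfying {\rm[A$_{\kappa_1}$]} and two sequences $L^{J,\pm}$ whose coefficients are smooth in $x$ and converge uniformly to those of $L$, such that
\begin{equation}\label{BAR}
\pm f\ge\frac12+L^{J,\pm}w^{J,\pm}\quad\text{in }\R^n,\qquad\|w^{J,\pm}\|_{C^\tau}\le\eta,
\end{equation}
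for some smooth $2\pi$-periodic functions $f$ and $w^{J,\pm}$ of $x_1$.
\end{proposition}

\begin{proof}[Proof in case {\rm(a)}]
\emph{Step 1: the kernel.} Let
$$
c_k(x)=\cos(2^kx_1),\qquad A=\int_{\R^n}(2-2\cos y_1)|y|^{-n-s}dy.
$$
Choose a real radial Schwartz function $\psi$ such that $\widehat\psi(\xi)=\int\psi(y)\cos(\xi\cdot y)\,dy$ is supported in $\{1/2<|\xi|<2\}$ and equals $A/2$ for $|\xi|=1$. Put $\Xi(y)=|y|^{n+s}\psi(y)$, so that $\sum_k|\Xi(2^ky)|\le C$. If
$$
b(x,y)=1+\sum_k\theta_k(x)\,\Xi(2^ky),
$$
then the identity $\delta_yc_k=-(2-2\cos(2^ky_1))c_k$ gives
\begin{equation}\label{SYMB}
Lc_k=-A2^{ks}(1-\theta_k)c_k.
\end{equation}

Fix an even integer $B\ge24/s$ and a smooth odd function $\chi:\R\to[-1,1]$ equal to $1$ on $[1,\infty)$. We will choose $K=K(n,s)$ large, and then $i_0$ large. For $i\ge i_0$, let $M_i=B^i$ and
$$
Z_i=\frac1{\sqrt{M_i}}\sum_{M_i\le k<2M_i}c_k,\qquad\chi_i=\chi(Z_i).
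$$
We define $L$ by
$$
\theta_k=\frac K{\sqrt{M_i}}\,c_k\,\chi_{i+1}\qquad\text{for }M_i\le k<2M_i,\quad i\ge i_0,
$$
with $\theta_k=0$ for all other $k$. To define $L^{J,\pm}$, we replace $\chi_{J+1}$ by $\pm1$ and delete the blocks with $i>J$.

The coefficients of $L^{J,\pm}$ differ from $b$ by at most $CKM_J^{-1/2}$. All these operators belong to (a) if $i_0$ is large. For $k$ in the $i$-th block and $t\ge1$,
$$
\omega_{\theta_k}(2^{-t})\le CKM_i^{-1/2}\min\{1,2^{2BM_i-t}\}\le CK\sqrt{B/t},
$$
as one sees by treating separately $M_i\ge t/(4B)$ and $M_i<t/(4B)$. So [A$_{\kappa_1}$] holds with $\kappa_1$ independent of $i_0$.

\emph{Step 2: one block.} In Steps 2 and 3, $L$ stands for $L^{J,+}$, and $\chi_{J+1}=1$. Fix $i_0\le i\le J$, and write $M=M_i$ and $\eps=M^{-1/2}$. Sums over $k$ run through $M\le k<2M$. Consider the Riesz type products
$$
E_k=\prod_{M\le j<k}(1-\eps c_j+5\eps^2),\qquad M\le k\le2M,
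$$
and the functions
$$
u=\frac\eps A\sum_k2^{-ks}E_kc_k,\qquad G=K\eps^2\sum_kE_kc_k^2.
$$
We claim that, for a suitable $K$,
\begin{equation}\label{ONEBLOCK}
Lu\ge E_{2M}-1+G\,(\chi_{i+1}-1/2).
\end{equation}

Let $r=2^k|y|$. We have $|\nabla^l\log E_k|\le C\eps2^{kl}$ for $l=1,2$, and
$$
|D_y\log E_k|\le C\eps\sum_{j<k}\min\{1,2^j|y|\}\le C\eps\log(1+r).
$$
For $r\le1$, it follows that $|D_yE_k|\le C\eps rE_k$ and $|\delta_yE_k|\le C\eps r^2E_k$. For $r\ge1$ and $\eps$ small,
$$
|D_yE_k|\le\big((1+r)^{C\eps}-1\big)E_k\le C\eps r^{s/2}E_k.
$$
Hence \eqref{PROD} gives $|L(E_kc_k)-E_kLc_k|\le C\eps2^{ks}E_k$. This constant is independent of $K$, because $b\le2$. By \eqref{SYMB} and the identity $-\eps c_kE_k=E_{k+1}-E_k-5\eps^2E_k$, we get
$$
Lu\ge E_{2M}-1+G\chi_{i+1}-C\eps^2\sum_kE_k.
$$
Since $c_{k+1}=2c_k^2-1$, we have $c_k^2+c_{k+1}^2\ge7/16$. Also, $1/2\le E_{k+1}/E_k\le2$. Grouping the terms in pairs, we obtain $G\ge cK\eps^2\sum_kE_k$. So \eqref{ONEBLOCK} holds for $K=K(n,s)$ large.

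Next, the inequality $\log(1+z)\ge z-z^2$, valid for $|z|\le1/2$, yields $E_{2M}\ge e^{3-Z_i}$ for small $\eps$. Thus $E_{2M}>7$ wherever $Z_i\le1$, and therefore
\begin{equation}\label{VOTE}
\chi_i\ge1-\tfrac27E_{2M}\qquad\text{in }\R^n.
\end{equation}
Finally, $E_k\le Ce^{\sqrt M}$. For $i_0$ large, the derivative bounds above give
\begin{equation}\label{SIZES}
\|u\|_{C^\tau}\le Ce^{\sqrt M}2^{-sM/2},\qquad\|G\|_{C^2}\le CKe^{\sqrt M}2^{4M}\le2^{5M}.
\end{equation}

\emph{Step 3: iteration.} By downward induction on $i$, we construct smooth periodic functions $w_i$ with
\begin{equation}\label{IND}
\chi_i\ge\frac12+Lw_i,\qquad\|w_i\|_{C^\tau}\le2^{-sM_i/4}.
\end{equation}
For $i=J+1$, take $w_i=0$. Assume that \eqref{IND} holds for $i+1$. By the choice of $B$ and \eqref{SIZES}, we have $\|G\|_{C^2}\|w_{i+1}\|_{C^\tau}\le2^{-M}$. As $G\ge0$, \eqref{ONEBLOCK} and \eqref{COMM} give
$$
Lu\ge E_{2M}-1+G\,Lw_{i+1}\ge E_{2M}-\frac32+L(Gw_{i+1}).
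$$
Set $w_i=\frac27(Gw_{i+1}-u)$. By \eqref{VOTE}, $\chi_i\ge\frac47+Lw_i$. By \eqref{SIZES},
$$
\|w_i\|_{C^\tau}\le C2^{-M}+Ce^{\sqrt M}2^{-sM/2}\le2^{-sM/4}.
$$
This closes the induction. With $f=\chi_{i_0}$ and $w^{J,+}=w_{i_0}$, we obtain \eqref{BAR} for the upper sign.

For the lower sign, repeat Steps 2 and 3 for $L^{J,-}$, with $-c_k,-Z_i,-\chi_i$ in place of $c_k,Z_i,\chi_i$. This substitution preserves $\theta_k$, $c_k^2$, \eqref{SYMB} and the relation $\chi_i=\chi(Z_i)$, so the argument is unchanged.
\end{proof}

In case (b), the kernel cannot be prescribed scale by scale. Instead, we use that a change of order of size $1/\log N$ multiplies the operator, at frequency $N$, by a factor of size one.

\begin{proof}[Proof in case {\rm(b)}]
\emph{Step 1: a cell problem.} Let $\Psi(z)=\max\{2z,z/2\}$. Let $\nu$ be the probability with masses $0.99$ at $1/100$ and $0.01$ at $100$. On $[1/100,100]$, consider the functions
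$$
z\mapsto\Psi^{-1}(3-z),\qquad z\mapsto\Psi^{-1}(z-1/3).
$$
Their $\nu$-means are less than $-0.4$ and $-0.1$, respectively, and each changes sign once. Approximate them uniformly, within $1/100$, by smooth functions $\gamma_+$ and $\gamma_-$ whose positive and negative parts are also smooth. These have negative $\nu$-means, and
$$
|\gamma_\pm|\le200,\qquad\pm z+\Psi(\gamma_\pm(z))\ge\Psi(\pm1)+\tfrac18.
$$
Fix an integer $B\ge16/s$ so large that
\begin{equation}\label{CHOICEB}
100\cdot200\,\big(100^{1/(B-1)}-1\big)\le\tfrac1{16}.
\end{equation}

There is a $2\pi$-periodic step function $q$, with values $1/100$ and $100$, whose law under the probability proportional to $q^{-B}d\vartheta$ is $\nu$. After a slight mollification, we obtain a smooth $q$, with values in $[1/100,100]$, such that $\int_0^{2\pi}\gamma_\pm(q)q^{-B}d\vartheta<0$. Multiplying the negative parts of $\gamma_\pm(q)$ by suitable constants in $[0,1]$, we get periodic functions $g_\pm$, with smooth positive and negative parts, such that
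\begin{equation}\label{CELL}
|g_\pm|\le200,\qquad\pm q+\Psi(g_\pm)\ge\Psi(\pm1)+\tfrac18,\qquad\int_0^{2\pi}g_\pm q^{-B}d\vartheta=0.
\end{equation}
Let $h_\pm$ be smooth periodic solutions of $(-\Delta)^{s/2}h_\pm=g_\pm q^{-B}$. Below, constants may depend on $B$ and on these functions, all of which depend only on $s$.

\emph{Step 2: the order.} Let $j_0$ be large. For $j\ge j_0$, put $N_j=2^{B^j}$, $q_j(x)=q(N_jx_1)$ and
$$
s_j=s+\sum_{i=j_0}^j\frac{B\log q_i}{\log N_i},\qquad s_{j_0-1}=s.
$$
The order of $L$ is $\sigma=\lim_js_j$. For $t\ge1$, it satisfies
$$
\omega_\sigma(2^{-t})\le C\sum_{j\ge j_0}B^{-j}\min\{1,2^{B^j-t}\}\le C/t.
$$
So [A$_{\kappa_1}$] holds with $\kappa_1$ independent of $j_0$.

Fix the sign in \eqref{BAR}, and let $G_{j_0}$ be the corresponding constant, $1$ or $-1$. Define
$$
G_{j+1}=G_j^+\,g_+(N_jx_1)+G_j^-\,g_-(N_jx_1),
$$
where $G_j^+,G_j^-\ge0$ are the positive and negative parts of $G_j$. By induction, these parts are smooth, with $C^2$ norms at most $C^jN_j^{2/B}$. By \eqref{CELL} and the positive homogeneity of $\Psi$,
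\begin{equation}\label{TELE}
|G_{j+1}|\le200|G_j|,\qquad q_jG_j-\tfrac18|G_j|\ge\Psi(G_j)-\Psi(G_{j+1}).
\end{equation}
Given $J\ge j_0$, choose a smooth function $\varrho$ of $G_{J+1}$, with values in $[1/2,2]$, such that $\varrho\,G_{J+1}\ge\Psi(G_{J+1})-1/8$. The approximating operator $L^J$ for the chosen sign has order
$$
\sigma^J=s_J+\frac{\log\varrho}{\log N_J}.
$$
These orders converge uniformly to $\sigma$. All of $\sigma^J$, $s_j$ and $\sigma$ lie within $CB^{-j_0}$ of $s$.

Put $\tilde q_j=q_j$ for $j\le J$, $\tilde q_{J+1}=\varrho$, and $\tilde q_j=1$ for $j>J+1$. For $j_0\le j\le J$, we then have
\begin{equation}\label{RATE}
N_j^{\sigma^J-s_{j-1}}=q_j^B\,\tilde q_{j+1}\,\Pi_j,\qquad\Pi_j=\prod_{l\ge1}\tilde q_{j+1+l}^{\,B^{-l}},
\end{equation}
and $|\Pi_j-1|\le100^{1/(B-1)}-1$.

\emph{Step 3: the correctors.} For $j_0\le j\le J$, let
$$
u_j=N_j^{-s_{j-1}}\big(G_j^+h_+(N_jx_1)+G_j^-h_-(N_jx_1)\big).
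$$
If $j_0$ is large, then $s_{j-1}\ge15s/16$, and
$$
\big\|N_j^{-s_{j-1}}G_j^\pm\big\|_{C^2}\le C^j(\log N_j)^2N_j^{2/B-15s/16}\le N_j^{-3s/4}.
$$
Also, $\|h_\pm(N_j\cdot)\|_{C^\tau}\le CN_j^{s/2}$. Hence $\|u_j\|_{C^\tau}\le2^{-j}$. By \eqref{COMM}, $-L^Ju_j(x)$ differs by at most $2^{-j}$ from
$$
N_j^{\sigma^J(x)-s_{j-1}(x)}\sum_\pm G_j^\pm(x)\big((-\Delta)^{\sigma^J(x)/2}h_\pm\big)(N_jx_1).
$$

The first factor is bounded, by \eqref{RATE}. So replacing $(-\Delta)^{\sigma^J(x)/2}$ with $(-\Delta)^{s/2}$ changes this expression by at most $CB^{-j_0}|G_j|\le|G_j|/16$. After the replacement, it equals $\tilde q_{j+1}\Pi_jG_{j+1}$. By \eqref{CHOICEB} and \eqref{TELE}, dropping $\Pi_j$ costs at most another $|G_j|/16$. We conclude that
$$
-L^Ju_j\ge\tilde q_{j+1}G_{j+1}-\tfrac18|G_j|-2^{-j}.
$$

Let $w=\sum_{j=j_0}^Ju_j$, so that $\|w\|_{C^\tau}\le2^{1-j_0}\le\min\{\eta,1/8\}$. Summing over $j$ and using \eqref{TELE},
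\begin{align*}
q_{j_0}G_{j_0}-L^Jw&\ge\sum_{j=j_0}^J\Big(q_jG_j-\frac18|G_j|\Big)+\varrho\,G_{J+1}-\frac18\\
&\ge\Psi(G_{j_0})-\frac14.
\end{align*}
Since $\Psi(1)=2$ and $\Psi(-1)=-1/2$, this is \eqref{BAR} with $f=q_{j_0}-5/4$, for either sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{NONUNIQ}]
Fix $\zeta\in C_c^\infty(B_1)$ with $\zeta(0)>0$ and $|L\zeta|\le1/4$ for all operators in (a) and (b). We may assume that $4\eta<\min\{1,\zeta(0)\}$. Take the objects given by Proposition \ref{BARRIER}.

Let $\PP^{J,\pm}$ solve the martingale problem for $L^{J,\pm}$, starting from a given point. By \eqref{BAR},
$$
\pm\E^{J,\pm}\int_0^1f(X_t)\,dt\ge\frac12-2\eta>0.
$$
The integral is a bounded continuous functional of the path. So Lemma \ref{STAB}(ii) gives two different solutions for $L$ from that point.

Along a subsequence, $w^{J,\pm}\to w^\pm$ uniformly, with $w^\pm\in C^\tau$. By Lemma \ref{STAB}(i), $Lw^\pm\le\pm f-1/2$ in $\R^n$. Hence
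$$
u=-w^-+\zeta-2\eta,\qquad v=w^+
$$
satisfy $Lu\ge f$ and $Lv\le f$. Moreover, $u\le v$ outside $B_1$, while $u(0)-v(0)\ge\zeta(0)-4\eta>0$. Thus comparison fails.

In case (a), we use two known facts on operators of constant order. First, problem \eqref{DIR} for $L^{J,\pm}$ has a viscosity solution $u^{J,\pm}\in C(\R^n)$; see \cite{Mou}. Second, such solutions have a bound and a modulus of continuity in $\R^n$ that depend only on $n,s,\Lambda$ and $\|f\|_\infty$; see \cite{CS1} and \cite[Section 3]{CS2}.

By \eqref{BAR}, $L^{J,\pm}(w^{J,\pm}-\zeta)<\pm f$. So the function $\pm u^{J,\pm}-w^{J,\pm}+\zeta$ has no global maximum in $B_1$. It is at most $\eta$ outside $B_1$, and therefore everywhere. This gives
$$
\pm u^{J,\pm}(0)\le2\eta-\zeta(0)<0.
$$
By compactness and Lemma \ref{STAB}(i), subsequences converge to solutions $u^\pm$ of \eqref{DIR} with $u^+(0)<0<u^-(0)$.
\end{proof}

\end{document}
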